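\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{\textbf{Theorem}}[section]
\newtheorem{lemma}[thm]{\textbf{Lemma}}
\newtheorem{prop}[thm]{\textbf{Proposition}}
\newtheorem{cor}[thm]{\textbf{Corollary}}
\newtheorem{ex}[thm]{\textbf{Example}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\p}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\widetilde\alpha}

\begin{document}
\title{Symplectic Tate homology modulo $p$ and the minimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We measure to what extent the fundamental class of a Liouville domain dies in the Goodwillie version of symplectic Tate homology modulo a prime $p$. As $p\to\infty$ this produces a real-valued invariant which is monotone under exact embeddings. For the Milnor fibre of a weighted homogeneous isolated singularity with minimal exponent $\ta$, we prove that the invariant equals $\max(\ta-1,0)$. So if the singularity is rational, its minimal exponent is determined by the symplectic Milnor fibre, and the semicontinuity of this exponent under deformations extends to all exact symplectic embeddings. We also obtain a sharp restriction on the cohomology rings of exact Lagrangians in Milnor fibres.
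\end{abstract}

\maketitle
\parindent=0pt
\parskip=4pt

\section{Introduction}

Goodwillie \cite{Go} proved that, over $\Q$, the localized $S^1$-equivariant homology of a free loop space only sees the fundamental group. Albers, Cieliebak and Frauenfelder \cite{ACF} and Zhao \cite{Zhao} defined this localization for Liouville domains, and embedding questions are named in \cite{ACF} as a motivation. The basic obstruction is that if the fundamental class of a Liouville domain dies in the localization, then so does that of every Liouville subdomain. In this paper we refine this alternative to a real number by working modulo large primes, and we identify the number with a classical invariant of singularities.

Let $(W,\lambda)$ be a connected Liouville domain of dimension $2n$ with completion $\wh W$. An {\em exact embedding} of another such domain $(W',\lambda')$ is an embedding $\iota$ of codimension zero for which $\iota^*\lambda-\lambda'$ is exact. With $u$ a variable of degree $2$, the constant loops define classes
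$$
 e_j:=[W]\,u^j\in SH^{S^1}(W;\F_p),\qquad j\geq0,
$$
satisfying $u^{-1}e_{j+1}=e_j$. By \cite[Theorem 1.1(d)]{ACF}, the Goodwillie version of symplectic Tate homology is the inverse limit of $SH^{S^1}$ along $u^{-1}$. The sequence $(e_j)$ is the fundamental class in this group. We define
$$
 \nu_p(W):=\inf\{j\mid e_j\neq0\},\qquad
 \nu(W):=\limsup_{p\to\infty}\frac{\nu_p(W)}{p}\in[0,\infty],
$$
and call $\nu(W)$ the {\em Tate threshold} of $W$. The analogue of $\nu_p$ over $\Q$ is the number of finite Gutt--Hutchings capacities \cite{GH}, which was considered as an embedding obstruction by Ganatra and Siegel \cite{GS}.

Now let $f\colon\C^{n+1}\to\C$, $n\geq2$, be a polynomial with an isolated critical point at the origin. We assume that $f$ is {\em weighted homogeneous}, i.e., there are rational weights $0<w_i<1$ with
$$
 f(e^{w_0t}z_0,\dots,e^{w_nt}z_n)=e^tf(z),\qquad t\in\C.
$$
The {\em Milnor fibre} $W_f$ is the intersection of $f^{-1}(1)$ with a large ball, with the standard Liouville form. The {\em minimal exponent} (or complex singularity index) of a singularity is the smallest number in its Hodge spectrum. In our case it equals
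$$
 \ta_f=w_0+\dots+w_n,
$$
and the singularity is rational if and only if $\ta_f>1$. We set
$$
 k_f(t):=\sum_{i=0}^n\lfloor w_it\rfloor-\lfloor t\rfloor .
$$
Our main result is the following.

\begin{thm}\label{thm:main}
(a) If $W'$ embeds exactly into $\wh W$, then $\nu_p(W')\geq\nu_p(W)$ for every prime $p$, and hence $\nu(W')\geq\nu(W)$.

(b) For every $f$ as above and every prime $p$,
$$
 \max_{0\leq t<p}k_f(t)\;\leq\;\nu_p(W_f)\;\leq\;\max_{0\leq t\leq p}k_f(t).
$$
The two bounds agree if $p$ is not the denominator of a weight.

(c) The Tate threshold of the Milnor fibre is
$$
 \nu(W_f)=\lim_{p\to\infty}\frac{\nu_p(W_f)}{p}=\max(\ta_f-1,0).
$$
\end{thm}

Here are some consequences.

(1) If a singularity $g$ deforms to a singularity $f$, then $\ta_f\geq\ta_g$. This is part of the semicontinuity of the spectrum, conjectured by Arnold and proved by Varchenko \cite{Va} and Steenbrink \cite{St} using mixed Hodge theory. Such a deformation also gives an exact embedding of $W_f$ into $\wh W_g$, see \cite{Ke}. By parts (a) and (c), the embedding alone forces the inequality.

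\begin{thm}\label{thm:semi}
Let $f,g$ be weighted homogeneous isolated singularities in $n+1\geq3$ variables with $\ta_g>1$. If $W_f$ embeds exactly into $\wh W_g$, then
$$
 \ta_f\geq\ta_g.
$$
In particular, if $\wh W_f$ and $\wh W_g$ are symplectomorphic, then $\ta_f=\ta_g$.
\end{thm}

For the last assertion, note that these Milnor fibres are simply connected, so every symplectomorphism is exact. Adding the squares of two new variables raises the minimal exponent by $1$. So the minimal exponent of {\em every} weighted homogeneous isolated singularity is a symplectic invariant:
$$
 \ta_f=\nu\bigl(W_{f+x^2+y^2}\bigr).
$$

(2) For a closed simply connected spin manifold $L$, all classes $e_j$ of the disk cotangent bundle $D^*L$ vanish over $\Q$ by Goodwillie's theorem. Modulo $p$ they carry information. For example, $\nu_p(D^*S^n)=(n-1)(p-1)/2$ for odd $p$. An estimate for general $L$ leads to the following result.

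\begin{thm}\label{thm:lag}
Let $L\subset\wh W_f$ be a closed, connected, spin, exact Lagrangian. Let $x\in H^d(L;\Z)$ be pulled back from $B\pi_1(L)$, and let $y_1,\dots,y_\ell\in H^*(L;\Z)$ have odd degrees. If $x\,y_1\cdots y_\ell$ is not a torsion class, then
$$
 d+\ell\leq n+2-2\ta_f.
$$
\end{thm}

The bound is attained in arbitrarily large dimensions, see Example~\ref{ex:sharp}.
\medskip

The closest earlier work concerns dilations \cite{SS} and their higher versions \cite{Li,Zhou}. Zhou \cite{Zhou} computed the order of dilation for many Brieskorn Milnor fibres and used it to obstruct embeddings. Other obstructions come from symplectic field theory \cite{GS} and from dimensions of wrapped Fukaya categories \cite{BC,HHL}. These invariants are integer-valued. McLean \cite{McL} recovered the log canonical threshold $\min(\ta_f,1)$ from the iterated monodromy. Theorem~\ref{thm:main} concerns the complementary range $\ta_f>1$ and needs only the Milnor fibre itself. For the dependence of equivariant capacities of star-shaped domains on the coefficients, see \cite{CGG,De}. The normalization by $p$ is modelled on the $F$-thresholds of commutative algebra \cite{MTW}.

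The proof of Theorem~\ref{thm:main} compares the ellipsoid $E=\{\pi\sum w_i|z_i|^2\leq1\}$ with a subdomain $U$ which is a rounded product of the Milnor fibre and a disk. The construction of $U$ is in the spirit of Mohnke's use of the Reeb flow in \cite{Mo}. At action level $T$, the disk contributes to the transfer map from $E$ to $U$ the factor $\lfloor T\rfloor!$ which appears in the computation of the Tate homology of $\C$ in \cite{ACF}. For $T<p$ this factor is invertible, which gives the lower bound. For $T$ just above $p$ it makes the transfer map vanish. We show that, as a result, no class of the Milnor fibre which is alive at this level can die later (Theorem~\ref{thm:inj}). This gives the upper bound.

{\em Remark. }
The threshold carries no further information when $\ta_f\leq1$. Weighted homogeneity is used in both bounds, and we do not know whether part (c) holds for all isolated hypersurface singularities.

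\section{Floer theoretic preliminaries}

From now on we fix a prime $p$ and use coefficients in $\F_p$.

\subsection{Filtered equivariant symplectic homology}

By a {\em period} of a Liouville domain $W$ we mean the period of a closed, not necessarily simple, Reeb orbit on $\p W$. For $0<T<T'$ which are not periods, we write $S^T(W)$ for the $S^1$-equivariant symplectic homology in action at most $T$, including the constant orbits, and $S^{(T,T']}(W)$ for the group in the action window $(T,T']$. If $W$ is simply connected and $c_1(W)=0$, these groups are graded by the Conley--Zehnder index. We use the following standard facts, see \cite{Vi,BO,GH} and \cite[Sections 5 and 8]{CO}.

{\bf (F1)} $S^T(W)$ is the equivariant Floer homology $FH^{S^1}$ of any Hamiltonian on $\wh W$ with slope $T$ at infinity, and $SH^{S^1}(W)=\varinjlim S^T(W)$. There are long exact sequences of $\F_p[u^{-1}]$-modules
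$$
 \cdots\to S^T(W)\to S^{T'}(W)\to S^{(T,T']}(W)\to\cdots.
$$
For small $T$ we have $S^T_*(W)=H_{*+n}(W,\p W)\otimes\F_p[u]$. So the classes $e_j$, of degree $n+2j$, are defined in each $S^T(W)$. We set $e_j=0$ for $j<0$.

{\bf (F2)} An exact embedding $\iota\colon U\to W$ induces transfer maps $\iota_!$ from the groups of $W$ to those of $U$. They are functorial, commute with the sequences in (F1), and send $e_j$ to $e_j$. The image of $\iota$ may touch $\p W$, because a slight enlargement of $W$ does not change the groups.

{\bf (F3)} Call a domain in $\wh W$ {\em star-shaped} if it is bounded by a graph over $\p W$ in the symplectization. For a smooth decreasing family of star-shaped domains, the transfer maps on $SH^{S^1}$ are isomorphisms. So are those on $S^T$, provided that $T$ is not a period of any member of the family.

{\bf (F4)} If $U$ is exactly embedded in a Liouville manifold $V$, then its groups are the direct limits of the action truncated groups $FH^{S^1}$ of Hamiltonians on $V$ which are negative on $U$. In this description transfer maps are continuation maps. A cofinal family is formed by {\em step Hamiltonians}, which grow steeply in a collar of $\p U$, then become constant, and grow again near infinity. For these, the identification with the groups computed in $\wh U$ is the projection which discards the orbits beyond the steep part.

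If $V$ is a product, one may use in (F4) Hamiltonians and almost complex structures which split outside a compact set, as in \cite{Oa}. Indeed, flattening such a Hamiltonian far out only creates orbits of very negative action, and afterwards the shape of the almost complex structure at infinity is irrelevant.

\textbf{Proof of Theorem~\ref{thm:main} (a): }
The image of $W'$ lies in a star-shaped domain containing $W$. By (F2) and (F3) we get a map $SH^{S^1}(W)\to SH^{S^1}(W')$ sending $e_j$ to $e_j$. \hfill$\square$

Note also that $\nu_p$ does not change if the Liouville form is multiplied by a positive constant.

The {\em upper index} $\mu_+$ of a path of symplectic matrices is the largest Conley--Zehnder index of nearby nondegenerate paths. It is additive under direct sums, and for the path $e^{2\pi iat}$, $t\in[0,1]$, it equals $2\lfloor a\rfloor+1$.

\begin{lemma}\label{lem:degree}
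Let $W$ be simply connected of dimension $2n$ with $c_1(W)=0$. Suppose that all periods exceed $T/p$, and that all closed Reeb orbits of period at most $T$ satisfy $\mu_+\leq\mu$. Then $e_j\neq0$ in $S^T(W)$ whenever $n+2j\geq\mu$.
\end{lemma}

\textbf{Proof: }
After a small perturbation, the orbits of period at most $T$ are nondegenerate, have index at most $\mu$, and have covering numbers $m<p$. Such an orbit contributes to the action spectral sequence the homology of the group $\Z/m$ with coefficients in a one-dimensional representation, shifted by its index (see \cite[Sections 3.2 and 4.2]{ACF}). Since $p\nmid m$, this group homology vanishes in positive degrees. Hence for small $\eta$ we have $S^{(\eta,T]}_*(W)=0$ for $*>\mu$, and the claim follows from (F1). \hfill$\square$

\subsection{Locality of transfer maps}

\begin{lemma}\label{lem:local}
Let $\iota\colon U\to E$ be an exact embedding of Liouville domains such that $\iota^*\lambda_E-\lambda_U$ has a primitive vanishing near $\iota^{-1}(\p E)$. Suppose that $a$ is the only period of $U$ or $E$ in $[T,T']$. Let $\Sigma\subset\p U$ be the union of the orbits of period $a$. Suppose that $\iota(\Sigma)$ is the union of the orbits of period $a$ on $\p E$, and that $\iota$ maps a neighbourhood of $\Sigma$ in $U$ onto a neighbourhood of $\iota(\Sigma)$ in $E$. Then
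$$
 \iota_!\colon S^{(T,T']}(E)\to S^{(T,T']}(U)
$$
is an isomorphism.
\end{lemma}

\textbf{Proof: }
We view $U$ as a subset of $E$. After changing $\lambda_E$ by an exact form supported in the interior of $E$, we may assume that it restricts to $\lambda_U$. Let $r_U,r_E\geq1$ be the Liouville coordinates outside $U$ and $E$, extended by $1$ over $U$ and $E$, respectively. On a collar of $\p U$ we have $r_E\leq r_U$, with equality along the Liouville trajectories starting near $\Sigma$.

Let $\chi$ be a convex function which is a small negative constant on $(-\infty,1]$, bends on a very short interval, and then has slope $T'$. The Hamiltonian $K=\chi(r_E)$ computes $S^{(T,T']}(E)$. Choose a step Hamiltonian $K'\geq K$ for $U$ which equals $\chi(r_U)$ until $\chi$ has become linear. By (F4), the map $\iota_!$ is the continuation map from $K$ to $K'$ followed by the projection onto the inner orbits of $K'$.

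In the window $(T,T']$, the orbits of $K$ and the inner orbits of $K'$ form one and the same compact family, namely $\Sigma$ at the level where $\chi'=a$. They all have the same action, and $K=K'$ on a neighbourhood $N$ of the family. Take the linear homotopy from $K$ to $K'$, with an almost complex structure which does not depend on the homotopy parameter over $N$. A continuation cylinder between two orbits of the family has zero energy, so it is constant.

Now fix a finite dimensional approximation of $ES^1$ and perturb the data, in the same way for $K$ and $K'$ over $N$. By Floer compactness, for a sufficiently small perturbation all continuation cylinders between the resulting generators lie in $N$. There the continuation equation is translation invariant, so its only rigid solutions are the constant ones. Thus the chain map is the identity on generators. \hfill$\square$

\begin{cor}\label{cor:coker}
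In the situation of Lemma~\ref{lem:local}, the map
$$
 \mathrm{coker}\bigl(S^T(E)\to S^T(U)\bigr)\longrightarrow
 \mathrm{coker}\bigl(S^{T'}(E)\to S^{T'}(U)\bigr)
$$
is injective.
\end{cor}

\textbf{Proof: }
Suppose that the image of $x\in S^T(U)$ in $S^{T'}(U)$ equals $\iota_!y'$. By the injectivity in Lemma~\ref{lem:local}, $y'$ maps to zero in $S^{(T,T']}(E)$, so it comes from some $y\in S^T(E)$. Then $x-\iota_!y$ dies in $S^{T'}(U)$, so it is the image of a class in $S^{(T,T']}(U)$ under the connecting map $\p$. By surjectivity this class has the form $\iota_!z$. Hence $x=\iota_!(y+\p z)$. \hfill$\square$

\section{Milnor fibres inside ellipsoids}\label{sec:geom}

\subsection{The open book}

On $\C^{n+1}$ consider
$$
 \lambda_0=\tfrac12\sum(x_idy_i-y_idx_i),\qquad H=\pi\sum w_i|z_i|^2,\qquad E=\{H\leq1\}.
$$
The Hamiltonian flow of $H$ is $\phi^t(z)=(e^{2\pi iw_jt}z_j)_j$. It is periodic and satisfies $f\circ\phi^t=e^{2\pi it}f$. Its generator $R$ is the Reeb field on $\p E$. The link $B=\p E\cap f^{-1}(0)$ is a regular level of $H$ in the invariant symplectic submanifold $f^{-1}(0)\setminus\{0\}$, and $\lambda_0(R)=1$ on $B$. So $\lambda_B=\lambda_0|_B$ is a contact form with Reeb flow $\phi^t$. We denote its discrete set of periods by $\PP$.

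On $\C$ we use the coordinates $\zeta=\sqrt{\rho/\pi}\,e^{2\pi i\theta}$ and the Liouville form $\rho\,d\theta$.

\begin{lemma}\label{lem:book}
There is a tubular neighbourhood $B\times D\subset\p E$ of $B$, with $D\subset\C$ a small disk, on which
\begin{equation}\label{eq:model}
 \lambda_0=(1-\rho)\lambda_B+\rho\,d\theta,\qquad
 \phi^t(b,\zeta)=(\phi^tb,e^{2\pi it}\zeta).
\end{equation}
Moreover, $\theta$ extends to a map $\p E\setminus B\to\R/\Z$ of the form $\theta=\frac1{2\pi}\arg f-a$, where $a$ is a smooth $\phi^t$-invariant real function.
\end{lemma}

\textbf{Proof: }
The differential $df$ identifies the conformal symplectic normal bundle of $B$ with $B\times\C$, equivariantly for the circle action in \eqref{eq:model}. The proof of the contact neighbourhood theorem \cite[Theorem 2.5.15]{Ge} can be carried out equivariantly. It gives an equivariant contactomorphism from the model \eqref{eq:model} onto a neighbourhood of $B$, whose normal derivative is homotopic to this identification. It preserves the contact forms, since both take the value $1$ on the generator of the action.

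The invariant circle-valued function $\frac1{2\pi}\arg f-\theta$ on $B\times(D\setminus0)$ is then null-homotopic. Its real lift is invariant as well. We obtain $a$ by multiplying the lift by a cutoff function of $\rho$, and we shrink $D$ accordingly. \hfill$\square$

Since $d\theta(R)=1$, the page $P=\theta^{-1}(0)$ is symplectic. Near $B$ we have $\lambda_0|_P=r\lambda_B$ with $r=1-\rho$. So $P$ is the interior of a Liouville domain $(W,\lambda_W)$ with boundary $(B,\lambda_B)$. In this section and the next, $W$ denotes this domain.

\begin{lemma}\label{lem:page}
$\nu_p(W)=\nu_p(W_f)$.
\end{lemma}

\textbf{Proof: }
Let $P_0=\{z\in\p E\mid f(z)>0\}$. The diffeomorphism $P_0\to P$, $z\mapsto\phi^{a(z)}z$, pulls $\lambda_0$ back to $\lambda_0+da$. On $V=f^{-1}(1)$ define
$$
 \psi(z)=\min_{s\in\R}\Bigl(s+\tfrac14\sum e^{-4\pi w_js}|z_j|^2\Bigr).
$$
The minimum is attained at the unique $s$ for which $q(z):=(e^{-2\pi w_js}z_j)_j$ lies on $\p E$. The map $q\colon V\to P_0$ is a diffeomorphism, and differentiating $\psi$ gives $-d\psi\circ i=q^*\lambda_0$.

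The form $q^*d\lambda_0$ is the pullback of the reduced K\"ahler form on the weighted projective space $\p E/S^1$, and $V$ is transverse to the $\C^*$-orbits. So $\psi$ is strictly plurisubharmonic. It is also exhausting. Its critical points correspond to points of $P_0$ where $\lambda_0=\frac1{2\pi}d\arg f$ on $T\p E$. These stay away from $B$, because $d\arg f$ blows up there.

Any two exhausting strictly plurisubharmonic functions on $V$ with compact critical sets have large sublevel sets with exact symplectomorphic completions \cite[Chapter 11]{CE}. By Theorem~\ref{thm:main} (a), all large sublevel sets of $\psi$ therefore have the same $\nu_p$ as $W_f$. They embed exactly into $W$. Conversely, a slightly shrunken copy of $W$ embeds exactly into one of them. \hfill$\square$

In particular, $W$ is diffeomorphic to $W_f$, simply connected, and has $c_1(W)=0$.

\subsection{Cutting along a page}

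Outside its skeleton, $\wh W$ is the symplectization $B\times(0,\infty)$ with $\lambda_W=r\lambda_B$. We extend $r$ continuously by zero over the skeleton, and we write $\varphi^t(b,r)=(\phi^tb,r)$. For $s>0$ let $x\mapsto s\cdot x$ be the Liouville flow on $\wh W$ for time $\log s$.

The map $\phi^1\colon P\to P$ preserves $\lambda_W$, so it commutes with the Liouville flow. By \eqref{eq:model} it equals $\varphi^1$ near $\p W$. Therefore
\begin{equation}\label{eq:monodromy}
 \phi^1=\varphi^1\quad\text{on }P\cap\{r>0\}.
\end{equation}
For $x\in\wh W$, $s>r(x)$ and $\theta\in\R$ we set
$$
 \Phi(x,s,\theta):=\sqrt s\;\phi^\theta(s^{-1}\cdot x)\in\C^{n+1}.
$$
This is a covering of the complement of the cone $\R_{\geq0}B$. It is injective for $\theta\in[0,1)$ and satisfies
\begin{equation}\label{eq:Phi}
 \Phi^*\lambda_0=\lambda_W+s\,d\theta,\qquad H\circ\Phi=s.
\end{equation}
By \eqref{eq:monodromy}, the function $r(x)$ descends to the image of $\Phi$. Extending it by $H$ over the cone, we get a continuous function $r$ on $\C^{n+1}$. It is homogeneous like $H$, and by \eqref{eq:model} it is smooth where it is positive.

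Given $\eps>0$, choose a smooth convex function $h_0\colon[0,\infty)\to(0,\infty)$ which is constant near $0$ and satisfies $h_0(r)=r$ for $r\geq\eps$. We equip $\wh W\times\C$ with the form $\lambda=\lambda_W+\rho\,d\theta$ and set
$$
 \Omega:=(\wh W\times\C)\setminus\bigl(\{r\leq\eps\}\times\R_{\geq0}\bigr).
$$

\begin{lemma}\label{lem:Psi}
There is an embedding $\Psi\colon\Omega\to\C^{n+1}$ with $r\circ\Psi=r$ and $H\circ\Psi=h_0(r)+\rho$ such that $\Psi^*\lambda_0-\lambda$ has a primitive vanishing on $\{r\geq\eps\}$.
\end{lemma}

\textbf{Proof: }
For $\rho>0$ and $0<\theta<1$ define
$$
 \Psi(x,\zeta):=\Phi\bigl(\varphi^{-h_0'(r)\theta}x,\;h_0(r)+\rho,\;\theta\bigr).
$$
Since $h_0'$ vanishes near $0$, this makes sense over the skeleton. By \eqref{eq:Phi},
$$
 \Psi^*\lambda_0=\lambda_W-r\,d(h_0'\theta)+(h_0+\rho)\,d\theta
 =\lambda+d\bigl((h_0-rh_0')\theta\bigr).
$$
For $r>\eps$ the formula for $\Psi$ is $1$-periodic in $\theta$ by \eqref{eq:monodromy}. If moreover $\rho$ is small, then in the model \eqref{eq:model} it reads
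$$
 \Psi\bigl((b,r),\zeta\bigr)=\sqrt{r+\rho}\;\bigl(b,\zeta/\sqrt{r+\rho}\bigr).
$$
So $\Psi$ extends smoothly to $\Omega$. It is symplectic, hence a local diffeomorphism. It is injective because its value determines $r$, $\rho$, $\theta$ (if $\rho>0$), and then $x$. \hfill$\square$

\subsection{Two families of domains}

Fix $\sigma_1\geq1$ and $0<\delta<1/2$, and put
$$
 c=\delta/\sigma_1,\qquad \eps=c/(3\sigma_1).
$$
Choose $h_0$ as above, and a smooth convex function $h_1$ with $h_1=c$ on $[0,2\eps]$ and $h_1(r)=r$ for $r\geq2c$. Then $h_1\geq h_0$ and $0\leq h_i-rh_i'\leq c$. For $\sigma\in[1,\sigma_1]$ define
\begin{align*}
 U_\sigma&:=\{\sigma h_1(r)+\rho\leq1\}\subset\wh W\times\C,\\
 E_\sigma&:=\{H+(\sigma-1)h_0(r)\leq1\}\subset\C^{n+1}.
\end{align*}
These are smooth decreasing families of star-shaped domains, and $E_1=E$. Let
$$
 B_\sigma:=\{r=1/\sigma,\ \zeta=0\}\subset\p U_\sigma.
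$$

\begin{prop}\label{prop:domains}
There is an exact embedding $\iota\colon U_1\to E$ such that the following holds for all $\sigma\in[1,\sigma_1]$.
\begin{enumerate}
\item[(i)] $\iota(U_\sigma)\subset E_\sigma$, and $\iota^*\lambda_0-\lambda$ has a primitive vanishing near $U_\sigma\cap\iota^{-1}(\p E_\sigma)$.
\item[(ii)] $\iota$ maps a neighbourhood of $B_\sigma$ in $U_\sigma$ onto a neighbourhood of $\iota(B_\sigma)$ in $E_\sigma$.
\item[(iii)] The closed Reeb orbits in $B_\sigma$ and $\iota(B_\sigma)$ have the periods $\tau/\sigma$, $\tau\in\PP$. Every other closed Reeb orbit on $\p U_\sigma$ or $\p E_\sigma$ has period in $[(1-\delta)m,m]$, where $m\geq1$ is the degree of $\theta$ along the orbit.
\end{enumerate}
\end{prop}

\textbf{Proof: }
Let $\Delta$ be the open disk $\{\rho<1-2c/3\}$. There is a Hamiltonian $G_t$ with compact support in $\Delta$ whose time-one map moves the smaller disk $\{\rho\leq1-c\}$ off the ray $\R_{\geq0}$. Let $\beta$ be a cutoff function which equals $1$ on $[0,\eps]$ and $0$ on $[2\eps,\infty)$. Let $\Theta$ be the time-one map of $\beta(r)G_t(\zeta)$ on $\wh W\times\C$. It preserves $r$. On $U_1\cap\{r\leq\eps\}$ we have $\rho\leq1-c$, so $\Theta(U_1)\subset\Omega$. We set $\iota:=\Psi\circ\Theta$.

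By Lemma~\ref{lem:Psi},
$$
 \Psi^{-1}(E_\sigma)=\Omega\cap\{\sigma h_0(r)+\rho\leq1\}.
$$
The map $\Theta$ preserves the set $\{r\leq2\eps\}\times\Delta$, on which $\sigma h_0+\rho<1$, and it is the identity elsewhere. Since $h_0\leq h_1$, it follows that $\iota(U_\sigma)\subset E_\sigma$, and that only points with $r>2\eps$ are mapped to $\p E_\sigma$. The form $\iota^*\lambda_0-\lambda$ has a primitive vanishing on $\{r>2\eps\}$, which proves (i). Near $B_\sigma$ we have $h_0=h_1=r$ and $\Theta=\mathrm{id}$, which proves (ii).

The first claim in (iii) is clear. Note that $\iota(B_\sigma)$ is the intersection of $\p E_\sigma$ with the cone $\R_{\geq0}B$. Away from $B_\sigma$ and $\iota(B_\sigma)$, the Hamiltonian flows of the two defining functions satisfy $\dot\theta=1$; for $E_\sigma$ this follows from \eqref{eq:Phi}. So a closed orbit has Hamiltonian period $m$. Its Reeb period is the integral of the Liouville form, which equals
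$$
 m\bigl(1-\sigma(h_1-rh_1')\bigr)\quad\text{or}\quad
 m\bigl(1-(\sigma-1)(h_0-rh_0')\bigr),
$$
respectively. Both numbers lie in $[(1-\delta)m,m]$. \hfill$\square$

\section{The Tate threshold of a Milnor fibre}

\subsection{Three computations}

We first describe the filtered groups of $E$, $U_\sigma$ and $W$.

\begin{lemma}\label{lem:E}
(a) In $S^T(E)$ we have $e_j=0$ for $j<\sum\lfloor w_iT\rfloor$.

(b) If $w_iT<p$ for all $i$, then $S^T(E)$ is spanned by the classes $e_j$.
\end{lemma}

\textbf{Proof: }
We have $S^T(E)=FH^{S^1}(TH)$. The only $1$-periodic orbit of $TH$ is the origin, of index $n+1+2\sum\lfloor w_iT\rfloor$. So $S^T(E)$ is a copy of $\F_p[u]$ starting in this degree. As $e_j$ has degree $n+1+2j$, this proves (a). In case (b), all periods of $E$ exceed $T/p$. By Lemma~\ref{lem:degree}, $e_j$ is then a generator for large $j$. Applying powers of $u^{-1}$ gives generators in all degrees. \hfill$\square$

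\begin{lemma}\label{lem:U}
Suppose that $m<T<(1-\delta)(m+1)$ for an integer $m\geq0$, and that $\sigma T\notin\PP$. Then there is an isomorphism
$$
 S^T_*(U_\sigma)\cong S^{\sigma T}_{*-2m-1}(W)
 \qquad\text{with}\qquad e_j\mapsto\pm\,m!\;e_{j-m}.
$$
For fixed $m$, these isomorphisms commute with the maps increasing $\sigma$ and $T$.
\end{lemma}

\textbf{Proof: }
Let $G=\sigma h_1(r)+\rho$. In (F4) we use the cofinal family of Hamiltonians $\chi(G)$, where $\chi$ is convex, slightly negative on $(-\infty,1]$, and linear with large slope shortly after $1$. Their nonconstant orbits correspond to closed orbits of the flow of $G$ near $\p U_\sigma$ of Hamiltonian period $\chi'$, and their actions are close to the Reeb periods.

On $B_\sigma$ the Hamiltonian and Reeb periods agree. Elsewhere the Hamiltonian period is an integer $m'$ and the Reeb period lies in $[(1-\delta)m',m']$. So an orbit has action below $T$ if and only if $\chi'<T$ along it. Hence lowering the slope of $\chi$ to $T$ removes exactly the orbits of action above $T$, and
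$$
 S^T(U_\sigma)\cong FH^{S^1}(TG)=FH^{S^1}\bigl(\sigma Th_1(r)+T\rho\bigr),
$$
compatibly with continuation maps.

To compute the last group we use split data which are perturbed only on $\wh W$. The only $1$-periodic orbit of $T\rho$ on $\C$ is the origin, which is nondegenerate of index $2m+1$. So the $\C$-component of every Floer cylinder is constant, and the linearized operator in this direction is invertible. The complex is therefore that of $\sigma Th_1(r)$, shifted by $2m+1$. The same holds for continuation maps with fixed $m$. This gives the isomorphism and its naturality.

To find the image of $e_j$, take a small $\eta>0$ and factor the continuation from $\eta G$ to $TG$ through $\eta\sigma h_1(r)+T\rho$. In the first step we use on $\wh W$ a fixed small Morse function and a fixed almost complex structure, independent of time and of the equivariant parameter. The $\wh W$-component of a solution can then be translated separately, so it is constant for rigid solutions. Hence the first step is the identity of $H_*(W,\p W)$ tensored with the map $S^\eta(D^2)\to S^T(D^2)$ for the disk $D^2=\{\rho\leq1\}$.

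By \cite[Section 5.1]{ACF}, the complex of the disk in action at most $T$ has generators $u^jx_k$ for $0\leq k\leq m$ and $u^jy_k$ for $1\leq k\leq m$, where $j\geq0$, $x_0$ is the constant orbit, and
$$
 \p x_k=0,\qquad \p y_k=x_{k-1}+k\,u^{-1}x_k.
$$
Its homology has the basis $u^jx_m$, and $u^jx_0$ is homologous to $\pm m!\,u^{j-m}x_m$. So the first step sends $e_j$ to $\pm m!\,[W]u^{j-m}$. The second step sends this class to $\pm m!\,e_{j-m}$. \hfill$\square$

\begin{lemma}\label{lem:index}
A closed Reeb orbit of period $\tau$ on $\p W=B$ has $\mu_+=n-1+2k_f(\tau)$.
\end{lemma}

\textbf{Proof: }
Along $B$ there is a $\phi^t$-invariant unitary splitting
$$
 \C^{n+1}=\xi\oplus\C R\oplus(\ker df)^\perp,
$$
where $\xi\cong TB/\R R$ is equivariantly isomorphic to the contact structure of $B$. The second summand is trivialized by $R$, and the flow acts trivially on it. The third is trivialized by $df$, and the flow acts on it by $e^{2\pi it}$. With respect to the resulting trivialization of $\det\xi$ we get
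$$
 \mu_+=\sum_{i=0}^n\bigl(2\lfloor w_i\tau\rfloor+1\bigr)-1-\bigl(2\lfloor\tau\rfloor+1\bigr)=n-1+2k_f(\tau).
$$
Any other trivialization of $\det\xi$, in particular the one coming from $W$, gives the same value, because $H^1(B;\R)$ vanishes on closed Reeb orbits. Indeed, each class is represented by an invariant closed form $\gamma$. Then $\gamma(R)$ is constant, and
$$
 \int_B\gamma(R)\,\lambda_B\wedge(d\lambda_B)^{n-1}=\int_B\gamma\wedge(d\lambda_B)^{n-1}=0
$$
since $n\geq2$. \hfill$\square$

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
$\nu_p(W)\geq k_f(t)$ for all $0\leq t<p$.
\end{prop}

\textbf{Proof: }
Choose $T\in(t,p)$ close to $t$, so that $k_f(T)=k_f(t)$ and none of the numbers $T$, $w_iT$ is an integer. Let $m=\lfloor T\rfloor$. Apply Proposition~\ref{prop:domains} with $\sigma_1=1$ and with $\delta$ so small that $T<(1-\delta)(m+1)$.

By Lemma~\ref{lem:E} (a) and (F2), $e_j$ vanishes in $S^T(U_1)$ for $j<\sum\lfloor w_iT\rfloor$. By Lemma~\ref{lem:U}, $m!\,e_{j-m}$ vanishes in $S^T(W)$ for these $j$. Since $m<p$, the factor $m!$ is invertible. So $e_i=0$ in $S^T(W)$ for all $i<k_f(T)$. \hfill$\square$

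\subsection{The upper bound}

Fix $T_0\in(p,p+\frac12)$ so close to $p$ that $w_iT_0<p$ for all $i$ and $(p,T_0]$ contains no period of $E$.

\begin{thm}\label{thm:inj}
With coefficients in $\F_p$, the map $S^{T_0}(W)\to SH^{S^1}(W)$ is injective.
\end{thm}

\textbf{Proof: }
It suffices to prove injectivity of $S^{T_0}(W)\to S^{\sigma_1T_0}(W)$ for every $\sigma_1>1$ with $\sigma_1T_0\notin\PP$. Apply Proposition~\ref{prop:domains} with this $\sigma_1$ and with $\delta<1/(2p+2)$. Then the only periods of $U_\sigma$ and $E_\sigma$ in the interval $I=(p,p+\frac12)$ are those of the orbits in $B_\sigma$ and $\iota(B_\sigma)$. For $\sigma\in[1,\sigma_1]$ and $T\in I$ with $\sigma T\notin\PP$ we set
$$
 C(\sigma,T):=\mathrm{coker}\bigl(\iota_!\colon S^T(E_\sigma)\to S^T(U_\sigma)\bigr).
$$
By (F2) there are commuting maps between these groups which increase $\sigma$ or $T$.

{\bf Step 1. }{\em $C(1,T_0)=S^{T_0}(U_1)$.}

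By Lemma~\ref{lem:E} (b), $S^{T_0}(E)$ is spanned by the classes $e_j$. By Lemma~\ref{lem:U} with $m=p$, their images in $S^{T_0}(U_1)$ are multiples of $p!$, hence zero.

{\bf Step 2. }{\em The map $C(1,T_0)\to C(\sigma_1,T_0)$ is injective.}

We use two facts.
\begin{enumerate}
\item[(A)] For $T<T'$ the map $C(\sigma,T)\to C(\sigma,T')$ is injective. Indeed, by Proposition~\ref{prop:domains} we can apply Corollary~\ref{cor:coker} at each of the finitely many periods between $T$ and $T'$.
\item[(B)] If $[\sigma T,\sigma'T]$ is disjoint from $\PP$, then $C(\sigma,T)\to C(\sigma',T)$ is an isomorphism. This follows from (F3).
\end{enumerate}
By (B), we only need to cross the finitely many parameter values $\tau/T_0$ with $\tau\in\PP$. Choose $T'\in I$ with $T'>T_0$ such that $(\tau,\tau T'/T_0]$ is disjoint from $\PP$. Then choose $\sigma<\tau/T_0<\sigma'$ so close together that $[\sigma T',\sigma'T']$ is disjoint from $\PP$. The composition
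$$
 C(\sigma,T_0)\to C(\sigma,T')\to C(\sigma',T')
$$
is injective by (A) and (B). It factors through $C(\sigma,T_0)\to C(\sigma',T_0)$, so this map is injective too.

Steps 1 and 2 show that $S^{T_0}(U_1)\to S^{T_0}(U_{\sigma_1})$ is injective. By Lemma~\ref{lem:U}, this is the map $S^{T_0}(W)\to S^{\sigma_1T_0}(W)$. \hfill$\square$

\textbf{Proof of Theorem~\ref{thm:main} (b) and (c): }
By Lemma~\ref{lem:page} we may replace $W_f$ by $W$. The lower bound in (b) is Proposition~\ref{prop:lower}.

Let $K=\max_{0\leq t\leq p}k_f(t)\geq0$. All periods of $W$ are at least $1/\max w_i>T_0/p$. Those below $T_0$ are at most $p$, so by Lemma~\ref{lem:index} the corresponding orbits satisfy $\mu_+\leq n-1+2K$. By Lemma~\ref{lem:degree}, the class $e_K$ is nonzero in $S^{T_0}(W)$. By Theorem~\ref{thm:inj} it is nonzero in $SH^{S^1}(W)$. Thus $\nu_p(W)\leq K$.

If no $w_ip$ is an integer, then $k_f$ jumps down at $t=p$, so the two bounds agree. Part (c) follows from (b) and the estimate $|k_f(t)-(\ta_f-1)t|\leq n+1$. \hfill$\square$

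\section{Computations and examples}

\subsection{Cotangent bundles}

For a closed spin manifold $L$ with free loop space $\LL L$, Viterbo's theorem gives an isomorphism $SH^{S^1}(D^*L)\cong H^{S^1}(\LL L)$ compatible with the constant loops (see \cite{Vi,Ab} and the proof of \cite[Theorem 1.2]{ACF}).

The completed Milnor fibre of $z_0^2+\dots+z_q^2$ is $T^*S^q$. For odd $p$ and $q\geq2$, Theorem~\ref{thm:main} (b) therefore gives
\begin{equation}\label{eq:sphere}
 \nu_p(D^*S^q)=(q+1)\frac{p-1}2-(p-1)=(q-1)\frac{p-1}2.
\end{equation}
Together with Theorem~\ref{thm:main} (a) and (c), applied to a Weinstein neighbourhood of $L$, the following estimate proves Theorem~\ref{thm:lag}.

\begin{prop}
Let $L$ be a closed connected spin manifold of dimension $n$, with classes $x,y_1,\dots,y_\ell$ as in Theorem~\ref{thm:lag}. Then for all large $p$,
$$
 \nu_p(D^*L)\leq(n-d-\ell)\frac{p-1}2.
$$
\end{prop}

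\textbf{Proof: }
Let $\Gamma=\Z/p\subset S^1$, and let $v\in H^2(B\Gamma)$ be the restriction of the generator of $H^2(BS^1)$. For a space $X$, say that $y\in H^*(X;\F_p)$ {\em has cost $j$} if $y\,v^j$ is the restriction to the constant loops of a class in $H^*_\Gamma(\LL X)$. Costs add under cup products and are preserved by pullbacks.

If a nonzero class $y\in H^n(L)$ has cost $j$, then $e_j\neq0$. To see this, multiply the extension of $y\,v^j$ by the generator of $H^1(B\Gamma)$, and integrate over the fibres of the circle bundle from the Borel construction for $\Gamma$ to that for $S^1$. The result is a class in $H^{n+2j}_{S^1}(\LL L)$ which pairs nontrivially with $[L]u^j$.

We now bound the costs of the reductions of integral classes of $L$.

(1) The class $x$ has cost $0$. Indeed, the inclusion of the constant loops into the contractible loops of $B\pi_1(L)$ is an equivariant map and a weak equivalence.

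(2) A class $y$ of odd degree $q$ has cost $(q-1)(p-1)/2$ for large $p$. By \cite{Se}, a nonzero multiple of $y$ is pulled back from $S^q$, so it suffices to treat the generator of $H^q(S^q)$. For $q=1$ this is (1). For $q\geq3$ and $j=(q-1)(p-1)/2$, the class $[S^q]u^j$ spans $H^{S^1}_{q+2j}(S^q)$ and survives in $H^{S^1}(\LL S^q)$ by \eqref{eq:sphere}. So the dual class extends over $\LL S^q$.

(3) Any class $z$ of degree $q$ has cost $q(p-1)/2$ for large $p$. Pull back the Steenrod power $z^{\otimes p}\in H^{pq}_\Gamma(L^p)$ under the equivariant map $\LL L\to L^p$ evaluating a loop at the points of $\Gamma$. By \cite[Chapter VII]{SE}, its restriction to the constant loops is a nonzero multiple of $z\,v^{q(p-1)/2}$, plus terms involving the Bockstein and the positive reduced powers of $z$. These terms vanish, because $z$ is integral and we may assume $2(p-1)>n$.

By Poincar\'e duality there is an integral class $z$ such that $x\,y_1\cdots y_\ell\,z$ is a nonzero class of degree $n$. For large $p$ its reduction is nonzero, and by (1)--(3) it has cost $(n-d-\ell)(p-1)/2$. \hfill$\square$

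\begin{ex}\label{ex:sharp}{\rm
Let $k$ be even and let $f$ be the Fermat quartic in $2k$ variables. Then $n=2k-1$ and $\ta_f=k/2$, so the bound in Theorem~\ref{thm:lag} is $k+1$. The real quartic hypersurface
$$
 \Bigl\{\sum_{i=1}^k(a_i^2+b_i^2-1)^2=\tfrac12\Bigr\}\subset\R^{2k}
$$
is diffeomorphic to $T^k\times S^{k-1}$. After a small generic real perturbation of the equation it persists as a real component, hence an exact Lagrangian, of a smooth complex quartic transverse to the hyperplane at infinity. Such quartics form a connected family, so their completions are exact symplectomorphic to $\wh W_f$. This Lagrangian has $k+1$ classes of odd degree with nonzero product, so the bound is attained.}
\end{ex}

\subsection{Milnor fibres}

{\bf Simple singularities. }
A simple surface singularity with Coxeter number $h$ has $\ta=1+1/h$, so its Milnor fibre has $\nu=1/h$. For the $A_k$-singularity and an odd prime $p\neq k+1$ we get
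$$
 \nu_p=\Bigl\lfloor\frac{p-1}{k+1}\Bigr\rfloor.
$$

{\bf Fermat polynomials. }
The Fermat polynomial of degree $b\geq3$ in $a+b$ variables has $\nu=a/b$. So every nonnegative rational number is the Tate threshold of a simply connected Stein domain.

{\bf Suspended curves. }
Fix $n\geq3$ and let $W(a,b)$ be the Milnor fibre of $z_0^a+z_1^b+z_2^2+\dots+z_n^2$, where $a,b\geq2$. By Theorem~\ref{thm:semi}, an exact embedding of $W(a,b)$ into the completion of $W(a',b')$ requires
$$
 \frac1a+\frac1b\geq\frac1{a'}+\frac1{b'}.
$$
For instance, $W(5,5)$ does not embed exactly into the completion of $W(3,14)$, and $W(6,6)$ does not embed exactly into the completion of $W(3,b')$ for any $b'$.

\end{document}
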